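\documentclass[a4paper,centertags,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ol}{\overline}
\newcommand{\ddbar}{\overline\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Siu's conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[]{On the existence of CR functions on compact pseudoconvex
CR manifolds without circle action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq3$ we construct a relatively compact domain
with smooth connected pseudoconvex boundary, strictly pseudoconvex almost
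everywhere, such that all meromorphic functions on the domain and all
CR functions on its boundary are constant. This disproves Siu's conjecture
on the noncompact analogue of the Grauert--Riemenschneider criterion.
For $n\geq5$ the conjecture fails even for real analytic boundaries.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

Let $\Omega$ be a relatively compact domain with smooth boundary $X$ in a
complex manifold of dimension $n\geq2$. A basic problem is to decide how
much positivity of the Levi form is needed to produce holomorphic functions
on $\Omega$ and CR functions on $X$. If $X$ is strictly pseudoconvex, then
$\Omega$ is holomorphically convex by Grauert's solution of the Levi problem
\cite{Gr58}. In dimension at least five, even an abstract compact strictly
pseudoconvex CR manifold embeds in some $\C^N$, by the theorem of Boutet de
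Monvel \cite{BdM75}. In dimension three this fails \cite{Ro65,AS70,BE90}.

Pseudoconvexity alone is not enough. Grauert \cite{Gr63} found domains with
Levi flat boundary on which every holomorphic function is constant.
In the presence of a circle action, however, a single strictly pseudoconvex
point changes the picture. The model is the solution of the
Grauert--Riemenschneider conjecture by Siu \cite{Si84,Si85} and Demailly
\cite{De85}: a semipositive line bundle $L$ over a compact connected complex
manifold is big as soon as it is positive at one point. The sections of the
powers of $L$ are the Fourier components of the holomorphic functions on the
disc bundle of $L^*$, so this disc bundle carries $n$ independent functions.
Hsiao and Li \cite{HL16} extended this to CR manifolds. They showed that a
compact connected pseudoconvex CR manifold with a transversal CR
$S^1$-action and a strictly pseudoconvex point has an abundance of CR
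functions of large frequency. In the strictly pseudoconvex case, Hsiao, Li
and Marinescu \cite{HLM16} proved that these functions, and the Szeg\H{o}
projectors onto them, are stable under $S^1$-invariant deformations. For
stability and instability without symmetry we refer to \cite{Ta75,Le92,CL92}.

Siu \cite{Si85} proposed that the existence of functions should not
depend on the circle action.

\begin{conjecture}
Let $\Omega$ be a relatively compact domain in a complex manifold. Assume
that its boundary is pseudoconvex at every point and strictly pseudoconvex
at a point $p$. Then some holomorphic function on $\Omega$ tends to infinity
along a sequence converging to $p$.
\end{conjecture}

For $n=2$ and connected real analytic boundary this follows from a theorem
of Diederich and Ohsawa \cite{DO82}, who showed that $\Omega$ is then
holomorphically convex. We show that the conjecture is false in all higher
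dimensions, and that there need not be any nonconstant function at all.

\begin{theorem}\label{main}
For every $n\geq3$ there is a relatively compact domain $\Omega$ in a
complex manifold of dimension $n$, with connected $C^\infty$ pseudoconvex
boundary $X$, such that:
\begin{enumerate}
\item $X$ is strictly pseudoconvex outside a closed set of measure zero;
\item every meromorphic function on $\Omega$ is constant;
\item every CR function in $L^1(X)$ is constant.
\end{enumerate}
\end{theorem}

Thus, in the theorems of Grauert and Boutet de Monvel, one may lose all
functions by weakening ``everywhere'' to ``almost everywhere'', and the
circle action cannot be removed from \cite{HL16}. The functions can
moreover be destroyed by an arbitrarily small deformation which takes place
in the strictly pseudoconvex part.

\begin{theorem}\label{main2}
For every $n\geq3$ there are a compact connected pseudoconvex CR manifold
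$(X,HX,J_0)$ of dimension $2n-1$ and a smooth deformation
$\{J_t\}_{t\in[0,\delta_0)}$ through pseudoconvex CR structures with the
following properties. The deformation is supported near two strictly
pseudoconvex points. The Szeg\H{o} projector of $J_0$ has infinite rank,
and the Szeg\H{o} projector of $J_t$ has rank one for every $t>0$.
\end{theorem}

Real analyticity does not restore the conjecture.

\begin{theorem}\label{main3}
For every $n\geq5$ there is a relatively compact domain $\Omega$ in a
complex manifold of dimension $n$, with connected real analytic pseudoconvex
boundary, and a strictly pseudoconvex point $p\in\partial\Omega$ across
which all holomorphic functions on $\Omega$ extend.
\end{theorem}

Our results do not decide the conjecture for smooth boundaries in complex
surfaces, or for domains in K\"ahler manifolds.

The proofs combine two ideas, both of which have predecessors. The first is
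the mechanism of Rossi's example \cite{Ro65,AS70}: on a suitable double cover
of a pseudoconcave end, Hartogs extension forces all functions to be even.
The second is that an end of a complex manifold may have a smooth
pseudoconvex compactification in which it accumulates on complex leaves
with contracting holonomy. For a compact leaf this occurs in the examples of
Diederich--Forn{\ae}ss \cite{DF82} and Nemirovski \cite{Ne99}; see also
Barrett \cite{Ba86}. A compact leaf corresponds to a periodic end, such as
those coming from Kato's global spherical shells \cite{Ka78}. The new point
is that Rossi's phenomenon occurs on a self-similar end of Cantor type. By
means of a horseshoe map we compactify a family of such pseudoconcave ends
by a smooth \emph{pseudoconvex} hypersurface. A deformation which breaks the
symmetry between the two sheets then removes the even functions.

Section \ref{s-prel} fixes the terminology and recalls some classical
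results. In Section \ref{s-cover} we construct the self-similar double
cover, and in Section \ref{s-comp} its pseudoconvex compactification.
Theorems \ref{main} and \ref{main2} are proved in Section \ref{s-inst}.
Section \ref{s-an}, which is independent of Sections
\ref{s-cover}--\ref{s-inst}, contains the proof of Theorem \ref{main3}.

\section{Preliminaries}\label{s-prel}

\subsection{Set up and terminology}
A domain is a connected open set. An open set $\Omega$ in a complex manifold
is \emph{smoothly bounded} if it is relatively compact and has a $C^\infty$
defining function. Its boundary $X$ is (strictly) pseudoconvex at a point if
the Levi form is positive semidefinite (definite) there. A \emph{CR function}
is a function $u\in L^1(X)$ with $\ddbar_bu=0$ in the sense of distributions.
The \emph{Szeg\H{o} projector} is the orthogonal projection of $L^2(X)$,
for any smooth volume form, onto the square integrable CR functions.
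A \emph{collar} of an open set $Z\subset X$ is a set $\Omega\cap O$, where
$O$ is an open neighborhood of $Z$ in the ambient manifold.

A smooth function is called (strictly) plurisubharmonic at a point if its
complex Hessian is positive semidefinite (definite) at that point. We fix a
smooth convex function $\chi:\R\to[0,\infty)$ with $\chi=0$ on $(-\infty,0]$
and $\chi'>0$ on $(0,\infty)$.

\subsection{Extension theorems}
We use Rad\'o's theorem, by which a continuous function that is holomorphic
off its zero set is holomorphic, and the following two results.

\begin{theorem}[Hartogs, Levi; see \cite{MP07}]\label{t-levi}
Let $D'\Subset D\Subset\C^m$ be convex domains, $m\geq2$. Every holomorphic
(meromorphic) function on $D\setminus\ol{D'}$ extends holomorphically
(meromorphically) to $D$.
\end{theorem}

\begin{theorem}[{Lewy, Tr\'epreau \cite{Tr86}; see
\cite[Chapters 7, 8]{BER99}}]\label{t-trep}
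Let $\Omega$ be smoothly bounded and pseudoconvex. Let
$Z\subset\partial\Omega$ be an open set which contains no germ of a complex
hypersurface. Then every CR function is, on $Z$, the distributional boundary
value of a holomorphic function on a collar of $Z$.
\end{theorem}

\subsection{Plurisubharmonic functions}

\begin{theorem}[{\cite[Theorem 1.3.8]{St07}}]\label{t-psh}
Every polynomially convex compact set $Q\subset\C^m$ is the zero set of a
smooth plurisubharmonic function $v\geq0$ on $\C^m$ which is strictly
plurisubharmonic off $Q$.
\end{theorem}

\begin{theorem}[Catlin \cite{Ca80}]\label{t-catlin}
Let $W$ be a smoothly bounded pseudoconvex domain which has a smooth strictly
plurisubharmonic function near $\ol W$. Then
$\mathcal O(W)\cap C^\infty(\ol W)$ is dense in $\mathcal O(W)$.
\end{theorem}

We also need a homogeneous regularized minimum. Take
$\eta\in C_0^\infty((\frac12,2))$ with $\eta\geq0$ and
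$\int\eta(s)\,ds=\int s\eta(s)\,ds=1$, and put
\begin{equation}\label{e-mu}
\mu(a,b)=\int\min(a,sb)\,\eta(s)\,ds,\qquad a,b>0.
\end{equation}
This function is smooth, positive, concave, nondecreasing in each variable
and homogeneous of degree one. In particular its two partial derivatives
never vanish together. It equals $\min(a,b)$ unless $\frac12<a/b<2$.

\section{A self-similar double cover}\label{s-cover}

Let $U=\{z\in\C:|z|<5/4\}$ and $a_j(z)=(z+2i^j)/3$ for $j=0,1,2,3$. The
discs $a_j(\ol U)$ are disjoint and contained in $U$. Let $E=\bigcup_ja_j(E)$
be the Cantor set determined by these maps, and let $\nu$ be the probability
measure on $E$ with $\nu=\frac14\sum_j(a_j)_*\nu$. A disc of radius $3^{-k}$
meets a bounded number of the $4^k$ disjoint discs of generation $k$. Hence
a disc of radius $s$ has measure $O(s^d)$, where $d=\log4/\log3>1$. As is
classical, it follows that the Cauchy transform
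\[
f(z)=\int\frac{d\nu(z')}{z-z'}
\]
is continuous on $\C$. It is holomorphic off $E$. Since
$\partial f/\partial\ol z=\pi\nu$, it is not holomorphic near any point of
$E$. The self-similarity of $\nu$ gives
\begin{equation}\label{e-f}
f(a_j(z))=\tfrac34f(z)+b_j(z),\qquad
b_j(z)=\frac14\sum_{k\neq j}\int\frac{d\nu(z')}{a_j(z)-a_k(z')},
\end{equation}
and $b_j$ is holomorphic near $\ol U$.

Write $x=(z,y)$ for the points of $\C^2$. Fix $L>4\max_j\max_{\ol U}|b_j|$
and put
\begin{gather*}
B=U\times\{|y|<L\},\qquad
A_j(z,y)=\bigl(a_j(z),\tfrac34y+b_j(z)\bigr),\\
Q=\{(z,f(z)):z\in E\}.
\end{gather*}
The maps $A_j$ are holomorphic and injective near $\ol B$, and the sets
$A_j(\ol B)$ are disjoint and contained in $B$. By \eqref{e-f} we have
$Q\subset B$, $Q=\bigcup_jA_j(Q)$ and
\begin{equation}\label{e-scale}
(y-f(z))\circ A_j=\tfrac34\,(y-f(z)).
\end{equation}
Let $B^{(k)}$ be the union of the images of $B$ under all $k$-fold
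compositions of the $A_j$. Then $B^{(k+1)}\Subset B^{(k)}$, and
$\bigcap_kB^{(k)}=Q$ by \eqref{e-scale}. By Lavrentiev's theorem the
polynomials in $z$ are dense in $C(Q)$, so $Q$ is polynomially convex.

Consider
\[
N=\{(x,\xi)\in(B\setminus Q)\times\C:\ \xi^2=y-f(z)\},
\]
with the proper projection $\pi:N\to B\setminus Q$ and the involution
$\sigma(x,\xi)=(x,-\xi)$. We use $(z,y)$ as local coordinates where
$\xi\neq0$, and $(z,\xi)$ where $z\notin E$. These charts cover $N$, because
$Q$ has been removed, and they are holomorphically compatible. So $N$ is a
complex surface, and $\pi$ is a double cover branched along the curve
$C=\{y=f(z),\ z\notin E\}$. By \eqref{e-scale}, $A_j$ lifts to the
biholomorphic map
\[
N\to\pi^{-1}\bigl(A_j(B)\setminus Q\bigr),\qquad
(x,\xi)\mapsto\bigl(A_j(x),\tfrac{\sqrt3}{2}\,\xi\bigr).
\]
The lift commutes with $\sigma$ and is again denoted by $A_j$.

\begin{proposition}\label{p-even}
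Let $D'\Subset D\Subset B$ be convex domains with $Q\subset D'$. Every
meromorphic function on $\pi^{-1}(D\setminus\ol{D'})$ is $\sigma$-invariant.
\end{proposition}

\begin{proof}
Otherwise there is a meromorphic $F\not\equiv0$ with $F\circ\sigma=-F$. Then
$F^2$ descends to a meromorphic function on $D\setminus\ol{D'}$ which has
odd order along $C$. By Theorem \ref{t-levi} it extends to $D$, where it is
a quotient $H_1/H_2$ of holomorphic functions. The function
$H=H_1H_2\not\equiv0$ vanishes on $C\cap(D\setminus\ol{D'})$.

The set $V=\{z\in U:(z,f(z))\in D\}$ is an open neighborhood of $E$. On $V$
the function $H(z,f(z))$ is continuous, compactly supported and holomorphic
off $E$. Its extension by zero is holomorphic on the connected set
$\C\setminus E$. Hence $H(z,f(z))\equiv0$ on $V$.

Let $V_0\subset V$ be a disc centered at a point of $E$. Since
$H\not\equiv0$, not all derivatives $\partial_y^kH$ vanish identically on the
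graph of $f$ over $V_0$. After replacing $H$ by one of them, we may assume
that on $V_0$
\[
H(z,f(z))\equiv0,\qquad g(z):=\partial_yH(z,f(z))\not\equiv0.
\]
By the implicit function theorem $f$, and therefore $g$, is holomorphic
where $g\neq0$. By Rad\'o's theorem $g$ is holomorphic, so its zeros are
isolated. The continuous function $f$ is then holomorphic on all of $V_0$,
which is a contradiction.
\end{proof}

\section{Pseudoconvex compactification of a pseudoconcave end}\label{s-comp}

\subsection{Two quotients by a horseshoe map}
Fix $n\geq3$. We write $\omega=(w,\zeta)\in\C\times\C^{n-3}$; the variable
$\zeta$ is absent if $n=3$. Let $\eps>0$ be a small number, to be fixed
below. Put $R_0=\eps^{-1/4}$, $R=\eps^{-3/4}$ and
\[
r(\omega)=|\zeta|^2-\Im w,\qquad
g_j(w,\zeta)=(j+\eps w,\sqrt\eps\,\zeta),\quad j=0,1,2,3.
\]
Then $r\circ g_j=\eps r$. Let
\[
\Delta=\{\omega:|w|<R\},\qquad
\Delta_j=g_j(\Delta)=\{\omega:|w-j|<\eps^{1/4}\},\qquad
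P=\Delta\setminus\textstyle\bigcup_j\Delta_j.
\]
We assume that $R_0>4$. Then the $\ol\Delta_j$ are disjoint and lie in
$\{|w|<4\}$. Let $\Delta^{(k)}$ be the union of the images of $\Delta$ under
all $k$-fold compositions of the $g_j$. We have
$K:=\bigcap_k\Delta^{(k)}=K_0\times\C^{n-3}$, where $K_0\subset\R$ is a
Cantor set of length zero. Note that $r\geq0$ on $K$.

Define a biholomorphic map
\begin{equation}\label{e-h}
h:B\times\Delta^{(1)}\to B^{(1)}\times\Delta,\qquad
h(x,g_j(\omega))=(A_j(x),\omega).
\end{equation}
Its iterate $h^k$ maps $B\times\Delta^{(k)}$ onto $B^{(k)}\times\Delta$. The
conditions $x\in Q$ and $\omega\in K$, as well as the sign of $r$, are
preserved by $h$ and $h^{-1}$. Formula \eqref{e-h} also defines a lift of $h$
to $N\times\Delta$. We identify two points if an iterate of $h$ maps one to
the other, and set
\[
Y=\bigl(B\times(\Delta\setminus K)\bigr)/h,\qquad M=(N\times\Delta)/h.
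\]

\begin{lemma}
$Y$ and $M$ are Hausdorff complex manifolds of dimension $n$, and the two
quotient maps are locally biholomorphic.
\end{lemma}

\begin{proof}
The graph of $h^k$ is a finite union of sets
$\{((x,g(\omega)),(A(x),\omega))\}$, with $g$ and $A$ compositions of the
$g_j$ and the $A_j$. So it is closed. A compact subset of
$B\times(\Delta\setminus K)$ misses the domain of $h^k$ for large $k$, and a
compact subset of $N\times\Delta$ misses its image. In both cases the graphs
of the iterates thus form a locally finite family, and there are no periodic
points. Hence the equivalence relation is closed, and the quotient map is
open and locally injective.
\end{proof}

Let $\Sigma=\{x\in Q\}\subset Y$ and $M_K=\{\omega\in K\}\subset M$; both sets
are closed. The involution $\sigma$ acts on $M$, and $\pi$ induces a branched
double cover
\[
\Pi:M\setminus M_K\to Y\setminus\Sigma.
\]
The remainder of this section is devoted to the following result. Its main
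point is that an end obtained by deleting the interior set $\Sigma$ acquires
a smooth pseudoconvex boundary in $M$.

\begin{theorem}\label{t-domain}
If $\eps$ is small enough, there is a smoothly bounded domain $W\subset Y$
with the following properties.
\begin{enumerate}
\item $\Omega_0=\Pi^{-1}(W\setminus\Sigma)$ is a smoothly bounded
pseudoconvex domain in $M$.
\item The set $Z=\partial\Omega_0\setminus M_K$ is connected and has full
measure in $\partial\Omega_0$. It is strictly pseudoconvex outside a closed
submanifold of $Z$ of real codimension two.
\item For $\omega$ near $\omega_*=(i,0)$, the slice
$D_\omega=\{x:(x,\omega)\in W\}$ is a convex domain with
$Q\subset D_\omega\Subset B$.
\item $W$ is Stein, and the bounded holomorphic functions are dense in
$\mathcal O(W)$.
\end{enumerate}
\end{theorem}

\subsection{A plurisubharmonic defining function}
Every point of $Y$ has exactly one representative in $B\times P$, namely the
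last point of its orbit. We use it to define functions on $Y$. Smoothness
must be checked over $\partial\Delta_j$: the nearby points
$(x,g_j(\omega))$ of $B\times\Delta_j$ are represented by $(A_j(x),\omega)$,
with $|w|$ close to $R$.

Let $\alpha$ be a smooth strongly convex exhaustion function of $B$ which is
negative on the closure of $B^{(1)}$, and let $B'=\{\alpha<0\}$. Let $v$ be
given by Theorem \ref{t-psh} for $Q$, and let $v_1>0$ be its minimum on
$\ol B\setminus\bigcup_jA_j(B')$. Choose a smooth $2\pi$-periodic function
$\gamma$ with values in $[\frac12,1]$ which equals
$\cos(\frac\theta2-\frac\pi4)$ for $0\leq\theta\leq\pi$. Put
\begin{align*}
\lambda(w)&=\frac{v_1}{4}\Bigl(|w/R_0|^{1/2}+|w/R_0|^{-1/2}\Bigr)
\gamma(\arg w),\\
m(w)&=|w|^{-1/2}+\sum_{j=0}^3|w-j|^{-3/2},\qquad
m_j(w)=\eps\,m(j+\eps w).
\end{align*}
The function $\lambda$ is harmonic in the upper half-plane. We have
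$\lambda\geq v_1/4$ everywhere and $\lambda\leq v_1/2$ for $|w|=R_0$. As
$\eps\to0$,
\[
m\sim\eps^{1/8},\ \ m_j\sim\eps^{-1/8}\ \text{ on }|w|=R_0,\qquad
m\sim\eps^{3/8},\ \ m_j\sim\eps^{5/8}\ \text{ on }|w|=R.
\]
We can therefore fix $\eps$ so small that, with $\mu$ as in \eqref{e-mu},
\begin{gather}
\lambda(w)>\max\nolimits_{\ol B}v\quad\text{if }|w|\leq4
\text{ or }|w|\geq R/2,\label{e-lam}\\
\mu(m,m_j)=m\ \text{ near }|w|=R_0,\qquad
\mu(m,m_j)=m_j\ \text{ near }|w|=R.\label{e-m}
\end{gather}
Let $\mathcal U\subset Y$ consist of the points $(x,\omega)\in B\times P$ such
that
\[
v(x)-\lambda(w)<v_1/2,\qquad\text{and}\quad x\in B^{(1)}\ \text{ if }
|w|\geq R_0.
\]
If $|w|=R_0$, the first condition already forces
$x\in\bigcup_jA_j(B')\subset B^{(1)}$. Together with \eqref{e-lam} this shows
that $\mathcal U$ is open. We define $\kappa$ and $\tau_0$ on $\mathcal U$ by
\begin{equation}\label{e-def}
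\begin{aligned}
\kappa&=r\,m,&\tau_0&=\chi(v-\lambda)+\chi(\alpha)
&&\text{if }|w|<R_0,\\
\kappa&=r\,\mu(m,m_j),&\tau_0&=\chi(v-\lambda)+\chi(\alpha\circ A_j^{-1})
&&\text{if }|w|\geq R_0,\ x\in A_j(B).
\end{aligned}
\end{equation}

\begin{lemma}\label{l-psh}
The functions $\kappa$ and $\tau_0$ are smooth on $\mathcal U$ and
plurisubharmonic at all points where $r\leq0$. Locally $\kappa$ is a function
of $\omega$ alone, and it is strictly plurisubharmonic in $\omega$ where
$r<0$. The function $\tau_0$ is strictly plurisubharmonic in $x$ where it is
positive.
\end{lemma}

\begin{proof}
Near a point with $|w|=R_0$ we have $x\in A_j(B')\subset B'$, so both terms
involving $\alpha$ vanish. The two formulas for $\kappa$ agree there by
\eqref{e-m}. In the chart $(x,\omega)$ near $B\times\partial\Delta_j$, the
relations \eqref{e-lam}, \eqref{e-m} and $r\,m_j=(r\,m)\circ g_j$ show that
$\kappa=r\,m$ and $\tau_0=\chi(\alpha)$ on both sides. This proves smoothness.

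For $b\in\R$ and $a\in\{\frac12,\frac32\}$ we have
\[
r\,|w-b|^{-a}=\bigl|(w-b)^{-a/2}\zeta\bigr|^2-|w-b|^{-a}\Im w .
\]
The first term is plurisubharmonic, and strictly so in $\zeta$. The second
depends only on $w$ and has Laplacian $\frac34|w-b|^{-a-2}\Im w$. Hence
$r\,m$ and $r\,m_j$ are strictly plurisubharmonic functions of $\omega$ on
$\{r<0\}$. So is $r\,\mu(m,m_j)=-\mu(-r\,m,-r\,m_j)$, by the properties of
$\mu$. The assertions on $\tau_0$ hold because $\lambda$ is harmonic for
$\Im w>0$, $\alpha$ is strictly plurisubharmonic, and $v$ is plurisubharmonic,
strictly so where $v>\lambda$. The points with $r=0$ are reached by
continuity.
\end{proof}

Let $\kappa_0<\infty$ be the supremum of $-\kappa$. Choose $c$ so large that
$c\,\chi(v_1/4)>\kappa_0$. By Sard's theorem we may also assume that $c$ is a
regular value of $-\kappa/\tau_0$ on $\{\tau_0>0\}$ and of the pull back of
this function by $\Pi$. Put
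\[
\rho_0=\kappa+c\tau_0,\qquad W_0=\{\rho_0<0\}\subset\mathcal U,\qquad
\Omega'=\Pi^{-1}(W_0\setminus\Sigma).
\]

\begin{lemma}\label{l-comp}
$W_0$ is smoothly bounded in $Y$, and $\Omega'$ is smoothly bounded in $M$.
\end{lemma}

\begin{proof}
The differentials of $\rho_0$ and $\rho_0\circ\Pi$ do not vanish on their
zero sets. Where $\tau_0>0$ this is the choice of $c$. Where $\tau_0=0$ we
have $d\tau_0=0$ and $r=0$, so $d\rho_0$ is a positive multiple of $dr$.

Next we show that $\{\rho_0\leq0\}$ is compact. The set
$B''=\{c\,\chi(\alpha)\leq\kappa_0\}$ is compact in $B$ and contains $B'$. A
point of $\{\rho_0\leq0\}$, represented in $B\times P$, satisfies
\begin{equation}\label{e-bounds}
r\leq0,\quad v-\lambda\leq v_1/4,\quad x\in B'',\quad\text{and }\
x\in\textstyle\bigcup_jA_j(B'')\ \text{ if }|w|\geq R_0.
\end{equation}
In particular $\zeta$ is bounded, so any sequence of such points has a
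subsequence converging in $B\times\ol P$. If the limit has $|w|<R$, it lies
in $\mathcal U$. If it has $|w|=R$, then the images of the subsequence under
$h^{-1}$ converge to a point of $B''\times\partial\Delta_j\subset\mathcal U$.
This proves the assertion on $W_0$.

By \eqref{e-bounds}, after applying $h^{-1}$ once if $|w|\geq R_0$, every
point of $W_0\setminus\Sigma$ has a representative with $x\in B''$ and
$|w|\leq R_0$. If $x\in B^{(2)}$, we go on applying $h^{-1}$ until
$x\in B^{(1)}\setminus B^{(2)}$. This happens after finitely many steps
because $x\notin Q$, and each step puts $\omega$ in $\Delta^{(1)}$. Thus
$\Omega'$ lies in the image of the compact set
\[
\pi^{-1}(B''\setminus B^{(2)})\times\{|w|\leq R_0,\ r\leq0\}
\subset N\times\Delta,
\]
and it is relatively compact in $M$.

Off $M_K$, the function $\rho_0\circ\Pi$ is a defining function for $\Omega'$.
To treat $M_K$, choose $k\geq2$ with $v<v_1/4$ on $B^{(k)}$. If
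$\omega\in\Delta^{(k)}\setminus K$, the last point of the orbit of
$(x,\omega)$ lies in $B^{(k)}\times P$. Hence it belongs to $\mathcal U$,
$\tau_0$ vanishes there, and $\rho_0$ has the sign of $r(\omega)$. Since
$r\geq0$ on $K$, we conclude that in the chart $N\times\Delta^{(k)}$ the set
$\Omega'$ is exactly $\{r<0\}$. This chart covers $M_K$.
\end{proof}

\subsection{Strict pseudoconvexity almost everywhere}
The boundary of $W_0$ still contains an open piece of $\{r=0\}$. We push this
piece inwards at every point outside $\Sigma$.

\begin{lemma}\label{l-bump}
Let $q\in\ol W_0\setminus\Sigma$ and $r(q)=0$. There is
$\tau\in C_0^\infty(\mathcal U\setminus\Sigma)$ with $\tau\geq0$ and
$\tau(q)>0$ which is plurisubharmonic at every point of $\ol W_0$, and
strictly plurisubharmonic in $x$ at those points of $\ol W_0$ where it is
positive.
\end{lemma}

\begin{proof}
Represent $q$ by $(x_0,\omega_0)\in B\times P$. For a small ball $V$ around
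$\omega_0=(w_0,\zeta_0)$, the set $B\times V$ embeds in $Y$, and by
\eqref{e-bounds} it meets $\ol W_0$ inside $B''\times V$. The holomorphic
function $\ell(\omega)=w-\ol w_0-2i\langle\zeta,\zeta_0\rangle$ has imaginary
part $|\zeta-\zeta_0|^2-r(\omega)$. So $\log|\ell+i|\geq0$ on $\{r\leq0\}$,
with equality only at $\omega_0$. Put
\[
\phi=v(x)-\tfrac12v(x_0)-A\log|\ell(\omega)+i|.
\]
Then $\phi(q)>0$, and for $A$ large $\{\phi\geq0\}\cap\ol W_0$ is a compact
subset of $(B\setminus Q)\times V$. Let $\tau$ be the product of $\chi(\phi)$
with a nonnegative cut-off function which equals one near this compact set and
is supported in $\mathcal U\cap((B\setminus Q)\times V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-domain}]
Choose functions $\tau_1,\tau_2,\ldots$ as in Lemma \ref{l-bump} such that
the sets $\{\tau_l>0\}$ cover $(\ol W_0\setminus\Sigma)\cap\{r=0\}$. Taking
the balls $V$ small, we may assume that all $\tau_l$ vanish over a fixed
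neighborhood of $\omega_*$. Put
\[
\rho=\rho_0+\sum_{l\geq1}\eps_l\tau_l,\qquad\eps_l>0.
\]
Let $r'$ be a defining function of $\Omega'$. On
$\ol{\Omega'}\setminus M_K$ we have $\rho_0\circ\Pi=e\,r'$ with $e$ smooth and
positive. Each $\tau_l\circ\Pi$ has compact support in $M\setminus M_K$, so
$(\tau_l\circ\Pi)/e$ is smooth on $\ol{\Omega'}$. We take the $\eps_l$ so small
that $\sum\eps_l\tau_l$ and $\sum\eps_l(\tau_l\circ\Pi)/e$ converge in
$C^\infty$ and are small in $C^1$. Then $\{\rho<0\}\subset W_0$ and
$\Pi^{-1}(\{\rho<0\}\setminus\Sigma)$ are still smoothly bounded, with defining
functions $\rho$ and $r'+\sum\eps_l(\tau_l\circ\Pi)/e$.

Over a neighborhood of $\omega_*$ we have
$\rho=\kappa(\omega)+c\,\chi(\alpha(x))$ with $\kappa<0$. Let $W$ be the
component of $\{\rho<0\}$ which contains the corresponding slices. Then (3)
holds.

We prove (4). At every point of $\ol W$ the complex Hessian of $e^\kappa$ is
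positive definite in $\omega$. For $r<0$ this follows from Lemma \ref{l-psh}.
For $r=0$ it follows because the Hessian of $\kappa$ is semidefinite, and
definite on the kernel of $\partial r$ in the $\omega$-space. Let $\psi$ be
equal to $|x|^2$ for $|w|\leq2R_0$ and to $|A_j^{-1}(x)|^2$ for $|w|\geq R/2$,
$x\in A_j(B)$, and in between let it be a smooth convex combination of the two
with weights depending on $|w|$. Then $\psi$ is smooth on $\mathcal U$ and
strictly plurisubharmonic in $x$. For $A$ large, $\psi+Ae^\kappa$ is therefore
strictly plurisubharmonic near $\ol W$. Since $\rho$ is plurisubharmonic on
$W$, adding $-1/\rho$ gives a strictly plurisubharmonic exhaustion. So $W$ is
Stein, and Theorem \ref{t-catlin} applies.

A connected Stein manifold of dimension at least two has one end, so
$\partial W$ is connected. Locally $\Sigma\cap W=Q\times\{r<0\}$ and
$\Sigma\cap\partial W=Q\times\{r=0\}$. As $Q$ is a Cantor set, these sets have
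topological codimension four. Hence $W\setminus\Sigma$ and
$\partial W\setminus\Sigma$ are connected. Both meet the branch locus, since
$C$ meets $D_{\omega_*}$ and $\partial D_{\omega_*}$. Therefore their
preimages $\Omega_0$ and $Z$ are connected. Being a component of a smoothly
bounded open set, $\Omega_0$ is smoothly bounded. Near $M_K$ its boundary is a
graph on which $\Im w$ is a smooth function of the other real coordinates.
Since $K_0$ has length zero, $Z$ has full measure.

At a point of $\partial W\setminus\Sigma$ we have $r<0$, for otherwise some
$\tau_l$, and hence $\rho$, would be positive. Thus $\kappa<0$, and one of
$\tau_0,\tau_1,\ldots$ is positive. All terms of $\rho$ are plurisubharmonic at
this point, one of them strictly in $x$, and $\kappa=\kappa(\omega)$ is
strictly plurisubharmonic in $\omega$. So $\rho$ is strictly plurisubharmonic
there. Consequently $Z$ is strictly pseudoconvex off the ramification divisor
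$\{\xi=0\}$. This divisor is transversal to $Z$, because along it the nonzero
differential of $\rho\circ\Pi$ annihilates the $\xi$-direction. This completes
(2). The pseudoconvexity in (1) follows by continuity of the Levi form.
\end{proof}

\section{Instability of the Szeg\H{o} projector}\label{s-inst}

Let $\Omega_0$ and $Z$ be as in Theorem \ref{t-domain}. Fix $p\in Z$ off the
ramification divisor. Choose holomorphic coordinates $u=(u_1,\ldots,u_n)$
centered at $p$ in which $\Omega_0$ is strongly convex and $\Re u_1<0$ on
$\ol\Omega_0\setminus\{p\}$. We use $u\circ\sigma$ as coordinates near
$\sigma(p)\neq p$.

For $j=1,\ldots,n$ let $\varphi_j$ be a smooth function on $\C$, vanishing to
infinite order at $0$, with
\[
\varphi_j(s)=\exp\bigl(-j\,(-s)^{-1/2}\bigr)\qquad
\text{for }|\arg(-s)|<3\pi/4.
\]
One obtains it by multiplying the right hand side by a cut-off function of
$\arg s$. The map
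\[
\Phi(u)=u+\varphi(u_1),\qquad\varphi=(\varphi_1,\ldots,\varphi_n),
\]
is a diffeomorphism near $0$, tangent to the identity to infinite order. It is
holomorphic off the closed wedge $T=\{\Re u_1\geq|\Im u_1|\}$, which meets
$\ol\Omega_0$ only at the origin.

On a small coordinate ball around $\sigma(p)$ we replace the complex structure
of $M$ by the one for which $\Phi\circ u\circ\sigma$ is a holomorphic chart, and
we delete the intersection of the boundary sphere of this ball with the wedge.
We obtain a complex manifold $M'\supset\ol\Omega_0$ whose complex structure
agrees with that of $M$ at all points of $\ol\Omega_0$.

\begin{lemma}\label{l-flat}
Let $F_1,F_2$ be germs of meromorphic functions at $0\in\C^n$. If
$F_1=F_2\circ\Phi$ on $\Omega_0$ near $0$, then $F_1$ is constant.
\end{lemma}

\begin{proof}
Write $F_1=a/b$ and $F_2=a'/b'$. Then $a\,(b'\circ\Phi)=b\,(a'\circ\Phi)$ on
$\ol\Omega_0$. Comparing Taylor series at $0$ gives $ab'=ba'$. So $F_1=F_2$,
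and $F_1=F_1\circ\Phi$ on $\Omega_0$.

Suppose inductively that $F_1$ does not depend on $u_1,\ldots,u_{j-1}$, and
choose $a,b$ independent of these variables. On $\Omega_0$ we have
\[
0=b\,(a\circ\Phi)-a\,(b\circ\Phi)=\sum_{k\geq j}\varphi_k(u_1)\,G_k(u),
\]
where
\[
G_k(u)=\int_0^1\bigl(b(u)\,\partial_ka(u+s\varphi)
-a(u)\,\partial_kb(u+s\varphi)\bigr)\,ds.
\]
There $\varphi_k=\varphi_1^k\neq0$. Dividing by $\varphi_j$ we find
$b\,\partial_ja-a\,\partial_jb=O(|\varphi_1(u_1)|)$ on $\Omega_0$. The left
hand side is holomorphic near $0$ and vanishes to infinite order along an open
cone, so it is identically zero. Hence $F_1$ does not depend on $u_j$.
\end{proof}

\begin{proposition}\label{p-const}
Let $F$ be meromorphic on an open subset of $M'$ which contains $p$,
$\sigma(p)$ and a collar of $Z$ in $\Omega_0$. Then $F$ is constant on a
collar of $Z$.
\end{proposition}

\begin{proof}
Since $Z$ is connected and $\sigma$-invariant, we may assume the same of the
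collar. By Theorem \ref{t-domain}(3) it contains
$\pi^{-1}(D\setminus\ol{D'})\times V$, for suitable convex domains
$Q\subset D'\Subset D\Subset D_{\omega_*}$ and a neighborhood $V$ of
$\omega_*$. For almost every $\omega\in V$ the restriction $F(\cdot,\omega)$ is
meromorphic, hence $\sigma$-invariant by Proposition \ref{p-even}. Therefore
$F=F\circ\sigma$ on the whole collar.

Near $p$ we have $F=F_1\circ u$, and near $\sigma(p)$ we have
$F=F_2\circ\Phi\circ u\circ\sigma$, with meromorphic germs $F_1,F_2$. The
invariance of $F$ says that $F_1=F_2\circ\Phi$ on $\Omega_0$. By Lemma
\ref{l-flat}, $F$ is constant near $p$, and so on the collar.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
In each of the two holomorphic charts $u$ and $\Phi\circ u\circ\sigma$ of $M'$,
the domain $\Omega_0$ is strongly convex near the origin, and its tangent
hyperplane is the one on which the first coordinate has real part zero. Fix a
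small $\delta>0$. By the \emph{caps} of a domain we mean its parts in these
charts on which that real part exceeds $-\delta$. Let $\beta\geq0$ be a smooth
function which is positive at $p$ and $\sigma(p)$ and supported in the two
coordinate balls of radius $\delta/2$. Let $r_0$ be a defining function of
$\Omega_0$, and put
\[
\Omega_t=\{r_0-t\beta<0\}\subset M',\qquad X_t=\partial\Omega_t,\qquad
0\leq t<\delta_0.
\]
If $\delta_0$ is small, the part of the boundary which has moved stays strongly
convex. So $\Omega_t$ is a smoothly bounded pseudoconvex domain with convex
caps. By Theorem \ref{t-domain}(2), $X_t$ is connected and strictly
pseudoconvex outside a closed set of measure zero.

Let $t>0$. Then $\Omega_t$ contains $\Omega_0$, $p$ and $\sigma(p)$. By
Proposition \ref{p-const}, every meromorphic function on $\Omega_t$ is constant.

Now consider a CR function on $X_t$. The set $Z_t=X_t\setminus M_K$ contains no
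germ of a complex hypersurface, because its weakly pseudoconvex points lie in a
manifold of dimension $2n-3$. By Theorem \ref{t-trep}, the function is the
boundary value on $Z_t$ of a holomorphic function $F$ on a collar of $Z_t$. The
slices of a cap on which the first coordinate is constant are convex domains of
dimension $n-1\geq2$ with boundary in $Z_t$. By Hartogs' theorem on these
slices, $F$ extends holomorphically to both caps of $\Omega_t$, after shrinking
the collar. Proposition \ref{p-const} now shows that $F$ is constant. Since $Z_t$
has full measure, the CR function is constant. Theorem \ref{main} follows, with
$\Omega=\Omega_t$.

For $t=0$, Theorem \ref{t-domain}(4) gives an infinite dimensional space of
bounded holomorphic functions on $W$. The boundary values of their pull backs to
$\Omega_0$ form an infinite dimensional space of bounded CR functions on $X_0$.
Finally, identify $X_t$ with $X_0$ by an isotopy supported near $p$ and
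$\sigma(p)$. The complex tangent bundles are contact structures there, so by
Gray's theorem we can arrange, with the same support, that they do not depend on
$t$. This proves Theorem \ref{main2}.
\end{proof}

\section{A real analytic example}\label{s-an}

In this section the Cantor set is replaced by a totally real sphere, and the
horseshoe map by a lattice in $SL_2(\C)$. The notation starts afresh.

Let $k=n-2\geq3$. On $\C^{k+1}$ we use the bilinear form
$a\cdot b=-a_0b_0+\sum_{j=1}^ka_jb_j$, and we write $w=(w',w'')$ with
$w'\in\C^4$. The group $G=SO_0(3,1)$ acts on $\C^4$ and fixes $w''$. Let
$\mathcal Q=\{[x]\in\mathbb P(\C^4):x\cdot x=0\}$. The real points of this
quadric form a totally real $2$-sphere $S$. On $\mathcal Q\setminus S$ we have
$x\cdot\ol x>0$, and $G$ acts transitively there. On the complex $n$-manifold
\[
\{([w],[x])\in\mathbb P^k\times(\mathcal Q\setminus S):\ w\cdot x\neq0\}
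\]
we normalize the representatives by $x\cdot\ol x=w\cdot x=1$, and put
\[
q=w'\cdot w',\qquad\delta=-w\cdot\ol w,\qquad\varrho=\tfrac14|q|^2-\delta.
\]
The functions $|q|^2$, $\delta$ and $\varrho$ are well defined, real analytic and
$G$-invariant.

Over $x_0=(0,1,i,0)/\sqrt2$ we write $w'=\beta x_0+\ol x_0+w_+e_++w_-e_-$, where
$e_\pm=(1,0,0,\pm1)/\sqrt2$. Then $q=2\beta-2w_+w_-$ and
$\delta=2\Re(w_+\ol w_-)-1-|\beta|^2-|w''|^2$, so that
\begin{equation}\label{e-ell}
\varrho=2\bigl|\beta-\tfrac12w_+w_-\bigr|^2+|w''|^2
+\tfrac12\bigl|w_+\ol w_--2\bigr|^2-1.
\end{equation}
In particular $w_+\neq0$ where $\varrho<1$. The stabilizer of $[x_0]$ consists of
rotations and boosts, and it acts simply transitively on the values
$w_+\in\C^*$. Normalizing $w_+=1$, we obtain a real analytic $G$-equivariant
diffeomorphism
\[
\{\varrho<1\}\cong G\times\mathcal E,
\]
where $\mathcal E\subset\C^{k-1}$ is an open ellipsoid. The set $\{\varrho<0\}$
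corresponds to a smaller concentric ellipsoid $\mathcal E_0$. We lift the complex
structure to the double cover $SL_2(\C)\times\mathcal E$, whose deck
transformation is $\sigma=-1$. Let $\Gamma\subset SL_2(\C)$ be a torsion free
cocompact lattice, and put
\[
M=(\Gamma\backslash SL_2(\C))\times\mathcal E,\qquad
\Omega_0=(\Gamma\backslash SL_2(\C))\times\mathcal E_0=\{\varrho<0\}.
\]
Then $\Omega_0$ is relatively compact in the complex manifold $M$, its boundary
is connected and real analytic, and $\sigma$ acts freely on $M$.

\begin{lemma}\label{l-an1}
$\partial\Omega_0$ is pseudoconvex, and strictly pseudoconvex on a dense set.
\end{lemma}

\begin{proof}
The boundary points with $q\neq0$ are dense. Near such a point $\delta>0$, and
a defining function is, in homogeneous coordinates,
\[
\Psi=\log(x\cdot\ol x)-\log(-w\cdot\ol w)+\log|w'\cdot w'|^2
-\log|w\cdot x|^2-\log4.
\]
We compute at $x=x_0$. Tangent vectors are pairs $(\dot w,\dot x)$ with
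$\dot w\cdot\ol w=0$ and $\dot x\in\operatorname{span}(e_+,e_-)$. The complex
Hessian of $\Psi$ is $\delta^{-1}\dot w\cdot\ol{\dot w}+\dot x\cdot\ol{\dot x}$,
which has signature $(n-1,1)$. Moreover
\[
\partial\Psi=V\cdot\dot w-w_\perp\cdot\dot x,\qquad
V=\frac{2w'}{q}-x_0+\frac{\ol w}{\delta},\quad w_\perp=w_+e_++w_-e_-,
\]
and $V\cdot w=0$. The square norm of $\partial\Psi$ for the form dual to the
Hessian is thus $\delta\,V\cdot\ol V+w_\perp\cdot\ol w_\perp$. With
$\delta'=-w'\cdot\ol{w'}=\delta+|w''|^2$ we find
\[
\delta\,V\cdot\ol V=1+\delta-\frac{4\delta\delta'}{|q|^2}
-4\delta\Re\frac\beta q,\qquad
w_\perp\cdot\ol w_\perp=-\delta'-1-|\beta|^2.
\]
On the boundary $4\delta=|q|^2$, and the sum of these two numbers is
\[
-\bigl|\beta+\tfrac12q\bigr|^2-2|w''|^2=-|2\beta-w_+w_-|^2-2|w''|^2.
\]
By \eqref{e-ell} this is negative on a dense subset of the boundary. A Hermitian
form of signature $(n-1,1)$ is positive definite on the kernel of a covector of
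negative square norm. The lemma follows.
\end{proof}

\begin{lemma}\label{l-an2}
Every holomorphic function on a $\sigma$-invariant domain in $M$ which contains
$\{\frac12|q|^2<\delta\}$ is $\sigma$-invariant.
\end{lemma}

\begin{proof}
Let $F$ be an odd holomorphic function, and lift it to $SL_2(\C)\times\mathcal E$.
Then $F^2$ descends to the set given in homogeneous coordinates by
\[
[x]\notin S,\qquad
\tfrac12(x\cdot\ol x)\,|w'\cdot w'|^2<-(w\cdot\ol w)\,|w\cdot x|^2.
\]
For $w$ near $e_0=(1,0,\ldots,0)$, the slice of this set contains $O\setminus S$,
with $O$ a fixed connected neighborhood of $S$. By Hartogs extension across a
totally real surface, $F^2(w,\cdot)$ extends holomorphically to $O$. If it is not
identically zero, it is nonzero at some point $s\in S$, because $S$ is maximally
totally real. It then has a holomorphic square root near $s$. Since $F$ is odd,
the double cover is trivial over a small meridian of $S$ at $s$.

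On the other hand, for $w=e_0$ such a meridian is an orbit of the circle of
rotations which fix $e_0$ and $s$. This circle generates $\pi_1(G)=\mathbb Z/2$.
So the cover is nontrivial over the meridian, and by continuity the same holds for
nearby $w$. Hence $F$ vanishes on an open set, and $F\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $D$ be the Levi determinant of $\varrho$, that is, the quotient of
$i\partial\varrho\wedge\ddbar\varrho\wedge(i\partial\ddbar\varrho)^{n-1}$ by a
$\sigma$-invariant real analytic volume form on $M$. On $\partial\Omega_0$ we have
$D\geq0$, and the least Levi eigenvalue is at least $c_0D$ for some $c_0>0$. Choose
a real analytic function $b\not\equiv0$ on $\Gamma\backslash SL_2(\C)$, with real
values, such that $b\circ\sigma=-b$. On $\{\varrho<\frac12\}$ put
\[
\varrho_t=\varrho+t\,|q|^2D^3b,\qquad\Omega=\{\varrho_t<0\},
\]
with $t>0$ small. Then $\partial\Omega$ is a real analytic graph over
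$\partial\Omega_0$. The point $y'\in\partial\Omega$ over $y\in\partial\Omega_0$ is at
distance $O(tD(y)^3)$ from $y$, and the $2$-jet of $\varrho_t$ at $y'$ differs from
that of $\varrho$ at $y$ by $O(tD(y))$. For small $t$ the least Levi eigenvalue at
$y'$ is therefore at least $c_0D(y)/2$. In particular $\Omega$ is pseudoconvex.

By Lemma \ref{l-an1} there is a strictly pseudoconvex point $p\in\partial\Omega$ at
which $|q|^2D^3b>0$. Then $\varrho_t(\sigma(p))<0$, so $\sigma(p)\in\Omega$. For
small $t$ the set
\[
\Omega\cap\sigma(\Omega)=\{\varrho+t\,|q|^2|D^3b|<0\}
\]
is bounded by a small Lipschitz graph over $\partial\Omega_0$. It is thus connected,
and it contains $\{\frac12|q|^2<\delta\}$. If $F\in\mathcal O(\Omega)$, then
$F=F\circ\sigma$ on this set by Lemma \ref{l-an2}. As $F\circ\sigma$ is holomorphic
near $p$, it extends $F$ across $p$.
\end{proof}

\end{document}
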